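\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\e{\epsilon}
\def\p{\partial}
\def\cL{\mathcal L}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\sE{\mathsf E}
\def\sS{\mathsf S}
\def\sV{\mathsf V}
\def\sm{\mathsf m}
\def\tk{\tilde\kappa}
\def\tx{\tilde x}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Semigeostrophic Blow-up]{Finite Time Blow-up in H\"older Spaces for the Periodic Semigeostrophic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that classical solutions of the two-dimensional periodic semigeostrophic equations can become singular in finite time, with no force and no boundary. The initial density is positive and H\"older continuous, so it lies in the class where the equations are locally well posed, and the Hessian of the Monge-Amp\`ere potential becomes unbounded. The same result follows in three dimensions. The singularity is produced by a front that uses the eccentricity of the sections of the potential to copy itself at smaller and smaller scales.
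\end{abstract}
\maketitle

\section{Introduction}

The basic example of a scalar that is transported by a velocity field obtained from it through an elliptic equation is the vorticity in the two-dimensional Euler equations,
\[ \p_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \Delta\psi=\omega. \]
H\"older continuous solutions exist for all time \cite{Wo}. The reason is that the Schauder estimate for the Poisson equation is linear, so that $\|D^2\psi\|_{L^\infty}$ grows at most like the logarithm of $\|\omega\|_{C^\alpha}$.

Replacing the Poisson equation by the Monge-Amp\`ere equation gives the semigeostrophic equations of meteorology. In dual variables on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ they read
\begin{equation}\label{SG}
\p_t\rho+(x-\nabla u)^\perp\cdot\nabla\rho=0,\qquad \det D^2u=\rho,
\end{equation}
where $u$ is convex, $u-|x|^2/2$ is periodic, and $(v_1,v_2)^\perp=(-v_2,v_1)$. Weak solutions exist globally \cite{BB,ACDF}; see \cite{F} for a survey. Loeper \cite{L} proved that a positive probability density $\rho_0\in C^\alpha(\mathbb T^2)$ gives rise to a unique solution $\rho\in L^\infty_tC^\alpha_x$, for a time depending only on $\alpha$, $\min\rho_0$ and $\|\rho_0\|_{C^\alpha}$. We call such solutions classical. This paper is about the following question.

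\medskip
\noindent\emph{Do classical solutions of \eqref{SG} exist for all time, as they do for the Euler equations?}
\medskip

Figalli, Jhaveri and Mooney \cite{FJM} showed that Caffarelli's $C^{2,\alpha}$ estimate \cite{C} depends polynomially, and not linearly, on $\|\rho\|_{C^\alpha}$. Their examples rule out the argument used for the Euler equations. In particular they contradict the linear Hessian bound from which global existence was deduced in the preprint \cite{Ch}. However, they are static, and do not tell whether the flow can produce such densities. Later work includes lower bounds for the lifespan near constant densities \cite{A}, estimates for $\p_tu$ for weak solutions \cite{Le,CGLWZ}, and the regularity of rotating waves \cite{MS}. We show that the answer is negative.

\begin{thm}\label{main}
There exist $\alpha\in(0,1)$ and a positive probability density $\rho_0\in C^\alpha(\mathbb T^2)$ whose classical solution of \eqref{SG} has a finite maximal time of existence $t_*$. Moreover,
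\[ \int_0^{t_*}\|D^2u(t)\|_{L^\infty}\,dt=\infty\qquad\text{and}\qquad \limsup_{t\to t_*}\|\rho(t)\|_{C^\beta}=\infty\quad\forall\beta>0. \]
\end{thm}

The function $u+x_3^2/2$ solves the three-dimensional periodic system, where uniqueness also holds \cite{L}. Hence the theorem is true on $\mathbb T^3$ as well. Our exponent $\alpha$ is very small, and we do not decide the question for $C^\infty$ data. In this respect the result is an analogue of those of Elgindi \cite{E} and C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} for the three-dimensional Euler equations.

The mechanism is as follows. As in the examples of Wang \cite{Wa} and \cite{FJM}, a density that oscillates on many scales can make the small sections of $u$ very eccentric. We use a thin front between the values $1$ and $1+a$, carrying spikes of many sizes, and we arrange that the eccentricity at its center switches on and off many times. When it is on, the flow near the center is a very strong shear along the front. When it is off, a small perturbation of the density can tilt the front. Tilting followed by shearing stretches the front and makes it thinner. After enough repetitions it is so thin that one more perturbation can draw on it a longer sequence of spikes, and the process starts again on a shorter time interval.

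The scheme of successive layers, each of which prepares the next, goes back to C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see \cite{ABC,Z} for its recent use in constructing singular Euler flows from smooth data. Those constructions amplify small perturbations. That is impossible for the transported quantity $\rho$, so here one jump of fixed size is carried down through all the scales. Our perturbations act only during the short time in which the shear has turned them upright, which is Orr's mechanism \cite{O}.

In Section~\ref{sec:MA} we prove estimates for the Monge-Amp\`ere equation near a flat front. In Section~\ref{sec:front} we construct the spikes. In Section~\ref{sec:proof} we prove Theorem~\ref{main} in several steps. The Appendix contains the continuity of solutions with respect to the data.

\section{Estimates for the Monge-Amp\`ere Equation}\label{sec:MA}

In this section $u$ is a $C^2$ convex solution of $\det D^2u=\rho$ with $|\rho-1|\le2a$. We fix $q\ge8$. Constants depend only on $q$, and $a$ is small in terms of $q$.

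A \emph{frame} is an oriented system of affine coordinates. In each frame we multiply $u$ by the constant that preserves the equation, and subtract its tangent plane at the origin. A \emph{tilt} is a change of frame $\tx_2=x_2-\beta x_1$. We assume that in some frame $u$ is uniformly close to $|x|^2/2$ in $B_1$, and we work only in a much smaller ball, whose size depends on $a$ and $q$.

\subsection{The shape of a section}
We use the partial Legendre transform. Set $p=u_1$ and $\zeta=p+ix_2$, and regard $v=x_1u_1-u$ and $X=x_1$ as functions of $\zeta$. Then
\[ \nabla v=(X,-u_2),\qquad dx=X_p\,d\zeta,\qquad \rho v_{pp}+v_{22}=0. \]
From now on $B_r$ is a ball in the $\zeta$ plane, and $\|\cdot\|_{q,r}$ is the averaged $L^q(B_r)$ norm.

Let $\rho_*$ be either a constant within $2a$ of $1$, or the flat front $1+a\mathbf 1_{\{x_2<0\}}$. We mean the latter unless we say otherwise. With $\cL=\rho_*\p_p^2+\p_2^2$ and $\vartheta=\rho-\rho_*$ we have $\cL v=-\vartheta X_p$. The homogeneous solutions of degree two of $\cL v=0$ are
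\[ v^\omega=\tfrac12\im\omega\,(p^2-\rho_*x_2^2)-\re\omega\,px_2,\qquad\omega\in\mathbb C. \]
Any solution is smooth in $p$, so its gradient has an expansion $\text{const}+\nabla v^\omega+O(|\zeta|^2)$.

The fundamental solution $\cG$ of $\cL$ is given by the method of images and satisfies $|\nabla\cG|\le C/|\zeta-\zeta'|$. For the flat front put $\bar a=\sqrt{1+a}$ and $c_a=1/(\pi+\pi\bar a)$. If $x_2\le0<x_2'$, then
\begin{equation}\label{green}
\cG(\zeta,\zeta')=\cG(\zeta',\zeta)=c_a\log|p+i\bar ax_2-\zeta'|.
\end{equation}
In particular the function $\Gamma=(\cG_{p2}-i\cG_{pp})(0,\cdot)$ satisfies
\begin{equation}\label{Gamma}
\Gamma(\zeta)=c_a\big(\bar a\im\zeta^{-2}+i\re\zeta^{-2}\big)\qquad\text{for }x_2>0.
\end{equation}

Let $\chi_r=\chi(\cdot/r)$, where $\chi\in C_c^\infty(B_1)$ equals $1$ in $B_{1/2}$. The function $v-\int\cG\chi_r\cL v$ solves the homogeneous equation near $0$. We call the coefficient $\omega$ in its expansion the \emph{shape} $z(r)=\sigma+iy$ of $u$. It is a linear functional of $v$, bounded by $C\sup_{B_r}|\nabla v|/r$. If $u=|x_1+zx_2|^2/2y$ and $\rho_*=1$, the shape is $z$. By definition,
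\begin{equation}\label{ode}
z(r')-z(r)=\int\big[\Gamma(\chi_r-\chi_{r'})\big](\zeta(x))\,\vartheta(x)\,dx.
\end{equation}

\begin{lem}\label{rough}
We have $y>0$, $\|\nabla X-(y,-\sigma)\|_{q,r}\le Cay$, and $|\nabla v-\nabla v^z|\le Cayr$ in $B_r$. Moreover,
\begin{equation}\label{mass}
|r\p_rz|\le Cy\,\sm(r),\qquad \sm(r):=\frac1{yr^2}\int_{\zeta^{-1}(B_r)}|\vartheta|\,dx\le Ca.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathsf X(r)$ be the $L^q$ mean oscillation of $\nabla X$ in $B_r$, divided by the average of $X_p$. Since $\Delta X=-\p_p((\rho-1)X_p)$, the Calder\'on-Zygmund estimate shows that $\mathsf X$ is small at the scale where $u$ is close to a paraboloid. It also gives $\mathsf X(\varkappa r)\le\mathsf X(r)/2+Ca$ for a fixed small $\varkappa$, as long as $\mathsf X(r)$ is small. Hence $\mathsf X\le Ca$ at all the scales we consider. Since $v_{22}=-\rho X_p$, the rest follows from Morrey's inequality and \eqref{ode}.
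\end{proof}

We label scales by the horizontal length $\ell=ry(r)$, which is increasing in $r$, and write $z(\ell)$ and $E_\ell=\zeta^{-1}(B_r)$. The lemma has the following consequences. The set $E_\ell$ is the ellipse $\{|x_1+zx_2|<\ell\}$ up to a factor $1+O(a)$. On $E_\ell\setminus E_{\ell/4}$,
\begin{equation}\label{crude}
u\asymp\frac{\ell^2}y,\qquad|u_1|\le\frac\ell y,\qquad u_2=(1+O(a))\frac{|z|^2}y\,x_2+O\Big(\frac{|z|}y|x_1|\Big).
\end{equation}
We measure distances between shapes in the hyperbolic metric of the upper half-plane $\mathbb H$. The shape moves by $O(a)$ when we halve the scale, or move the origin within $E_\ell$. Up to the same error, a tilt replaces it by $z/(1+\beta z)$.

\subsection{The velocity near a flat front}
We measure the distance from $\rho$ to $\rho_*$ by the length
\[ W(\ell)=\frac1y\sup_{\zeta'}\int_{E_\ell}\frac{|\vartheta(x)|\,dx}{|\zeta'-\zeta(x)|}. \]
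It is subadditive in $\vartheta$. H\"older's inequality and the $L^q$ bound for $X_p$ give
\begin{align}
W&\le Cw\,(r/w)^{2/q}&&\text{if $\vartheta$ is supported in $\{|x_2|\le w\}$,}\label{slab}\\
W&\le Cb\min\{1,\mu^{1/3}\}\,\ell/y&&\text{if $|\vartheta|\le b$ and $\textstyle\int_{E_\ell}|\vartheta|\,dx\le b\mu\ell^2/y$.}\label{sparse}
\end{align}
For the second bound, split the integral at $|\zeta'-\zeta|=\mu^{2/3}r$.

\begin{lem}\label{flat}
Let $\eta>0$ be nondecreasing, with $\ell^{-1/2}\eta(\ell)$ nonincreasing. Let $w(\ell)=\ell\eta(\ell)+\delta$, and define $\ell_*$ by $\ell_*\eta(\ell_*)=\delta$. Assume that, for some $D\geq1$, we have $W\le Dw$ at all scales $\ell\le\ell_+$, and $1/y(\ell_+)\le D\eta(\ell_+)$. Then for $\ell\le\ell_+/8$,
\begin{equation}\label{flat1}
|\nabla v-\nabla v^{z(\ell)}|\le Cy\min\{Dw(\ell),\ell/y\}\qquad\text{in }E_\ell.
\end{equation}
Given $x$, define $\ell_x$ by $\ell_x=4|x_1|+4|z(\ell_x)|(|x_2|+\delta)$. Assume also that $\ell_x,\ell_*\le\ell_+/16$, that $|\log(\ell_x/\ell_*)|\le D$, and that $|z|\min\{\eta,1/y\}\le D$ between these two scales. Then, with $(\lambda,\lambda')=\nabla u(\ell_*,0)/\ell_*$,
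\begin{equation}\label{flat2}
|u_1(x)-\lambda x_1-\lambda'x_2|\le CD^4\big(w(|x_1|)+|x_2|\big).
\end{equation}
\end{lem}

\begin{proof}
Write $v$ as a homogeneous solution in $B_{r_+}$ plus the potential of $-\vartheta X_p$, and split the potential into dyadic shells. The part generated in $B_{4r}$ has gradient at most $CyDw(\ell)$. A larger shell, of radius $r'$ and scale $\ell'$, contributes to $\nabla v$ a constant, a term $\nabla v^\omega$, and an error $C(r/r')^2y(\ell')W(\ell')$. Since $y$ varies slowly, this error is at most $CyD\ell(\ell/\ell')^{3/4}w(\ell')/\ell'$. These errors add up to at most $CyDw(\ell)$. The homogeneous part is treated in the same way, using the hypothesis at $\ell_+$. Since $\nabla v(0)=0$, this and Lemma~\ref{rough} give \eqref{flat1}.

Let $w_0(\ell)$ be the minimum in \eqref{flat1}. In $E_\ell$ we have
\[ u_1=(x_1+\sigma x_2)/y+O(w_0),\qquad u_2=\sigma u_1+y\rho_*x_2+O(yw_0). \]
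We use the first formula at the scale $\ell_x$, where $w_0\le CD^2(w(|x_1|)+|x_2|)$. From one dyadic scale to the next, $1/y$ changes by $O(w_0/\ell)$ and $\sigma/y$ by $O(|z|w_0/\ell)$. Between $\ell_x$ and $\ell_*$, the first change multiplied by $|x_1|$ is at most $CD^2(w(|x_1|)+|x_2|)$, and the second is at most $CD^2$. At the scale $2\ell_*$, the pair $(1/y,\sigma/y)$ equals $(\lambda,\lambda')$ up to the same errors. Summing gives \eqref{flat2}.
\end{proof}

\subsection{Dependence on time}
Now let $\rho$ be transported by
\[ U=(u_2,\,-u_1+\dot\varphi x_1), \]
where $\dot\varphi$ depends only on time, and assume that $\nabla u$ is $C^1$ in $(t,x)$. We write $\dot p$ for the derivative of $u_1$ along the flow, and $\psi=\p_tv=-\p_tu$. Set
\[ \sV=1+|\dot\varphi|\frac{|z|^2}y,\qquad\sS=\frac{|\dot z|}y+\sV,\qquad \sE=\frac1{yr}\min_{c_1,c_2,\omega}\|\nabla(\psi-c_1X-c_2x_2-v^\omega)\|_{2,r}. \]
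The integral of $\rho\psi_p^2+\psi_2^2$ in $\zeta$ equals that of $\cof D^2u\,\nabla\p_tu\cdot\nabla\p_tu$ in $x$. Hence a change of frame transforms $\dot z/y$ and $\sE$ covariantly, up to $O(a\sS+\sE)$ and the normalized relative velocity of the two frames.

\begin{lem}\label{time}
Assume that $\sE\le C\sqrt a\,\sS$ at some radius $r_+$. Then for $r\le r_+/4$:
\begin{enumerate}
\item[(a)] $\sE\le C(a+\sqrt a\,(r/r_+)^{1/4})\,\sS$, and $|r\p_r\dot z|\le Cy\big(\sm\,\sS+(\|\rho-1\|_{4,r}+\|\vartheta\|_{4,r})\sV\big)$.
\item[(b)] For $r'\in[r/2,r]$, $\ \dot z(r')-\dot z(r)=\int\p_p[\Gamma(\chi_r-\chi_{r'})]\,\dot p\,\vartheta\,dx+O(y\sV)$.
\item[(c)] For every $\e'>0$ there is $\e''>0$ such that, if $r\le\e''r_+$, $\sm\le\e''$ on $[\e''r,r/\e'']$, and $\sV\le\e''\sS$, then in $B_r$
\[ |X-yp+\sigma x_2|\le\e'yr,\qquad|\dot p-(\dot\sigma x_2-\dot yp)/y|\le\e'r\sS. \]
The first inequality needs only the hypothesis on $\sm$.
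\end{enumerate}
\end{lem}

\begin{proof}
The measure $-\Delta v$ is the image under $\zeta$ of the transported measure $(\rho-1)dx$, and $X_p\dot p=-\psi_p+U_1-X_2U_2$. Therefore
\begin{equation}\label{psi}
\p_p(\rho\psi_p)+\psi_{22}=\dv\mathcal F,\qquad\mathcal F=(\rho-1)(U_1-X_2U_2,\;X_pU_2).
\end{equation}
By Lemma~\ref{rough}, $\|\mathcal F\|_{2,r}\le Cyr\|\rho-1\|_{4,r}\sV$. The functions $X$ and $x_2$ solve the homogeneous equation. Compare $\psi-c_1X-c_2x_2-v^\omega$ with its harmonic replacement in $B_r$. In the Taylor polynomial of the latter, replace the linear part by a combination of $X$ and $x_2$, and the quadratic part by some $v^{\omega'}$. This has relative cost $O(a)$, and we get
\[ \sE(\varkappa r)\le\varkappa^{1/2}\sE(r)+Ca(|\omega|/y+\sV). \]
From $r$ to $\varkappa r$, the optimal $\omega/y$ and $c_1/r$ change by at most $C(\sE(r)+\sE(\varkappa r))$. Also $c_1\to0$ as $r\to0$, because $\nabla\p_tu(0)=0$. It follows that $|c_1|/r$ and $|\dot z-\omega|/y$ are $O(\sE+a\sS)$, and that $\sS$ changes by a factor $1+O(\sqrt a)$ at each step. This gives the bound for $\sE$.

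The same iteration applies around any particle of $B_r$, in the frame that follows it. There $-c_1$ converges to the value of $\dot p$ at that particle, with increments $O(r\sS(r'/r)^{3/4})$ at radius $r'$. Hence, as in Campanato's theorem, $\dot p(r\,\cdot)/(r\sS)$ is bounded in $C^{1/2}(B_1)$. Testing \eqref{psi} with $\Gamma(\chi_r-\chi_{r'})$ gives (b) and the rest of (a).

Part (c) follows by compactness. Normalize so that $r=1$ and $z=i$, and let $\e''\to0$. Then $v$ and $\psi/\sS$ converge to entire solutions of $\cL v=0$ that vanish to first order at $0$ and grow less than cubically. These are of the form $v^\omega$. The function $\dot p/\sS$ converges uniformly, and its limit is identified from $X_p\dot p=-\psi_p+o(\sS)$.
\end{proof}

\section{Construction of the Front}\label{sec:front}

We now design a graph $x_2=g(x_1)$ such that, when $\rho=1$ above it and $\rho=1+a$ below it, the shape at small scales is a prescribed function of the shape at scale one.

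On $\mathbb H$ we use the coordinates $s=\log|z|$ and $\nu=\sigma/y$. Hyperbolic area is $ds\,d\nu$, and dilations are translations in $s$. We compare maps on sectors $\{s\le C,\ |\nu|\le C\}$ in the norm
\begin{equation}\label{norm}
\sup e^{-s}\big(|\Phi-\Psi|+|D\Phi-D\Psi|\big).
\end{equation}

A \emph{spike} of size $d$, height $h\in\mathbb R$ and width $\varpi$ is a function $hd\,f_0(\pm x_1/d)$. Here $f_0$ is a smooth cutoff that equals $1$ on $[1,1+\varpi]$ and is supported within $\varpi^2$ of this interval. Suppose that the graph has one spike of size $1$, and no other between the scales $\varpi$ and $1/\varpi$. By \eqref{ode} and Lemma~\ref{time}(c), between these scales the shape changes by
\begin{equation}\label{spike}
a\varpi\big(V_h^\pm(z)+o(y^2)\big),\qquad V_h^\pm(z):=\int_0^h\Gamma\Big(\frac{\pm1+zt}y\Big)dt,
\end{equation}
as $\varpi\to0$, uniformly on sectors. By Lemma~\ref{time}(b,c), $\dot z$ changes by $a\varpi(DV_h^\pm\dot z+o(y^2\sS))+O_\varpi(y\sV)$. For $h>0$, \eqref{Gamma} gives
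\[ V_h^\pm=c_ay^2(\bar a\im f\,\p_\sigma+\re f\,\p_y),\qquad f(z)=\frac h{1\pm hz}. \]
The hyperbolic divergence of this field is $c_a(\bar a-1)y^2\im f'$. It is essential for us that it does not vanish. The field $V=V_1^++V_1^-$ corresponds to $f=2/(1-z^2)$. It is tangent to the axis $\{\nu=0\}$, and its divergence is negative where $\arg z=\pi/6$ and $|z|$ is large.

\begin{lem}\label{control}
Consider a time-dependent field on $\mathbb H$ that is the sum of a nonnegative multiple of a dilate of $V$ and a compactly supported Hamiltonian field. Its time-one map can be approximated in the norm \eqref{norm} by finite compositions of forward flows of the fields $V_h^\pm$.
\end{lem}

\begin{proof}
Consider the fields whose forward flows are limits of such compositions, in $C^\infty$ on a given compact subset of $\mathbb H$ together with a closed half-disc around $0$. By the product and commutator formulas, they form a closed convex cone whose largest linear subspace is a Lie algebra (see \cite{J}). All our fields vanish to second order on $\{y=0\}$, so this convergence implies convergence in \eqref{norm}.

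Expanding $V_h^\pm$ to first order as $h\to0$ from both sides, and then to second order as $h\downarrow0$, we see that the Lie algebra contains
\[ X_1=y^2\p_y,\qquad X_2=\bar ay^3\p_\sigma+\sigma y^2\p_y. \]
Their Hamiltonians are $\sigma$ and $(\sigma^2-\bar ay^2)/2$. Applying $X_1$ repeatedly to the latter gives $y^k$ for all $k\ge3$. Since $X_2(\sigma^jy^k)=k\sigma^{j+1}y^{k+1}+\bar aj\sigma^{j-1}y^{k+3}$, we then obtain $y^3$ times any polynomial in $(y,\sigma y)$. These functions approximate every compactly supported Hamiltonian, by the Weierstrass theorem.
\end{proof}

Let $c=10^{-3}$, and let $\e>0$ be a small absolute constant with $c/\e\in\mathbb N$. For a large multiple $m$ of $1/\e$, set
\begin{equation}\label{param}
K=e^m,\qquad T=K^{-\e},\qquad P=K^{\e^2},\qquad\Xi=K^{\e^3/2},\qquad y_0=K^{1-c}.
\end{equation}

\begin{prop}\label{front}
There is $\gamma\in(0,a)$ such that the following holds for all $N,s_0\ge1$, with
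\[ \kappa(\ell)=\max\{\ell^\gamma,1/K\} \]
and constants independent of $m$. There are $\e_0>0$, a scale $\ell_0\asymp K^{-1/\gamma}$, and a sum $g$ of $O(m)$ spikes of at most two widths, with geometrically decreasing sizes in $(\ell_0,1)$. The function $g$ does not depend on $s_0$, and $|g'|\le C\kappa(|x_1|)$. Write $Z=z(\ell_0)$ and $Y=\im Z$, and assume that on a time interval $I$:
\begin{enumerate}
\item[(A)] The shape at scale $1$ has $|\nu|\le\e$, $|\dot\nu|\le\e\dot s$, $\Xi\le\dot s\le\Xi^4$ and $\sE\le\sqrt a\,\dot s$. Its coordinate $s$ starts in $[-s_0-1,-\e^2]$ and ends in $[\e^2,\e]$.
\item[(B)] $|\dot\varphi|\le4/Y$. In $E_{100}$, $\rho$ is within $m^{-3}$ of $1$ above, and of $1+a$ below, the set $\{|x_2-g(x_1)|\le\e_0\kappa(|x_1|)(|x_1|+\ell_0)\}$.
\end{enumerate}
Then, after removing a final part of $I$, we have:
\begin{enumerate}
\item[(i)] $|z|\le Cy$ and $1/C\le y\le C\min\{Y,1/\kappa(\ell)\}$ for $\ell_0\le\ell\le1$. This holds for as long as \textup{(B)} does.
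\item[(ii)] $I$ is a union of $2N+4$ intervals, on each of which $Y$ is comparable to a monotone function.
\item[(iii)] A final subinterval $I_0$ of length at most $TP$ contains intervals $J_1<\dots<J_{N+1}$ of length at least $T/P$. We have $Y\le K^{18c}$ on each $J_i$, and $Y\le K^{c/2}$ there except within $K^{-c/3}$ of the endpoints. On the rest of $I_0$, $Y\ge K^{18c}/C$. The component of $I_0\setminus\bigcup J_i$ preceding each $J_i$ has $\int Ydt\ge KT/P$.
\item[(iv)] After $J_{N+1}$, $\log(|Z|/y_0)$ increases through $[-s_0,\e/2]$ on an interval $\hat I$. There $Z$ has $|\nu|\le\e^2$, $|\dot\nu|\le\e^2\dot s$ and $K^{3/4}\le\dot s\le K^{3/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: A map with a saddle and a trap.} Let $\Omega$ be smooth and nondecreasing, with $\Omega(s)=s$ on $[-1/2,4]$ and $\Omega=-1$ for $s\le-2$. Let $G_0$ be the sum of $-\p_s$ and a compactly supported Hamiltonian field, with
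\[ G_0=\Omega\,\p_s-\nu\Omega'\,\p_\nu\qquad\text{on }\{s\le3,\ |\nu|\le1\}. \]
Choose a disc in $\{s>4\}$ on which $\dv V<0$, and an arc that continues the axis from $s=3$ to this disc. There is a Hamiltonian field $G_1$, compactly supported in $\{s>3\}$, such that $G=G_0+\e^3V+G_1$ flows along the arc into the disc and points strictly inward on its boundary. Indeed, these conditions only involve the Hamiltonian and its normal derivative on the arc and the circle. The one constraint is the total flux through the circle, and it has the right sign.

Let $F$ be the time-one map of $G$. Consider sequences that satisfy, in the coordinates $(s,\nu)$,
\begin{equation}\label{pseudo}
\begin{aligned}
|z_{j+1}-F(z_j)|&\le\e_2(e^{s_j}+1/m),\\
|\dot z_{j+1}-DF(z_j)\dot z_j|&\le\e_2(e^{s_j}+1/m)|\dot z_j|+C,
\end{aligned}
\end{equation}
for $j<m$, with $|\dot s_0|\ge\Xi$. Call $\max\{|\nu|,|\dot\nu/\dot s|\}$ the deviation, and assume that it is initially at most $\e$. For small $\e_2$, the formula for $G_0$ gives the following facts.

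As long as $s_j\le1$, the sign of $\dot s_j$ is preserved, and the deviation is at most an absolute constant times the sum of $\e_2$ and its initial value. While $-1/10\le s_j\le1$, the deviation decays exponentially to $O(\e_2)$, and $|\dot s_j|$ is multiplied by $e^{1+O(\e^2)}$ at each step. Once $s_j<-1/10$, we say that the sequence has \emph{fallen off}. From then on $s_j\to-\infty$ linearly and the errors are summable. Hence $e^jz_j$ moves a bounded distance and $\dot s_j$ changes by a bounded factor. Finally, there is $\nu_1\in(0,\e^2)$ such that a sequence that enters $[1,3]\times[-\nu_1,\nu_1]$ is carried into the disc and stays there.

\smallskip
\emph{Step 2: A zigzag.} Fix $\e_2\ll\nu_3\ll\nu_2\ll\nu_1$, independently of $N$. Choose an area-preserving diffeomorphism $\Psi$ that is supported in $[-3,3]\times[-1,1]$, and is therefore Hamiltonian, as follows. It is the identity on $\{s\le1,\ |\nu|\le\nu_3\}$. It maps $[1,2]\times[-\nu_3,\nu_3]$ onto a thin zigzag in $\{|\nu|\le\nu_2\}$. The zigzag first advances beyond $s=2$, and then crosses $\{|s|\le2\}$ backward and forward $N+1$ times, turning in $\{2\le|s|\le5/2\}$. On each crossing $\Psi$ is diagonal and affine. Such a map exists because the rectangle has area $2\nu_3\ll\nu_2$.

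\smallskip
\emph{Step 3: The graph.} Lemma~\ref{control} applies to $z\mapsto eF(z)$. We approximate the resulting flows by Euler steps \eqref{spike}, placing consecutive spikes at scale ratio $\varpi^2$. This gives a finite block of spikes, which occupies the scales $[e^{-1/\gamma},1]$ for some $\gamma<a$, and changes the shape by a map as close to $eF$ as we wish. Another block does the same for $\Psi$. Let $g$ consist of $\e m$ blocks of the first kind, the block for $\Psi$, and $(1-\e)m$ more blocks of the first kind. After each block of the first kind we divide all heights by $e$. Let $\ell_0$ be the scale at which the last block ends.

Let $e^jz_j$ be the shape after $j$ blocks of the first kind. The discrepancy allowed by (B) contributes $C\e_0y\kappa+Cm^{-3}$ to $\sm$, and $y\kappa\le Ce^{s_j}$ in the next block. So for small $\e_0$ the first line of \eqref{pseudo} holds by induction, and similarly for $\Psi$. We stop $I$ at the first time when some $s_j$ with $j\le\e m$ reaches $2$; necessarily $j=\e m$. Until then every sequence falls off, stays near the saddle, or is trapped. This gives (i), and hence $\sV\le C$. Lemma~\ref{time} then gives the second line of \eqref{pseudo}. (The blocks begin and end where the front is flat, so there it makes no difference whether we differentiate at fixed $r$ or fixed $\ell$.)

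\smallskip
\emph{Step 4: Conclusion.} We have $Y\asymp e^j$ if the sequence falls off at step $j$, and $Y\asymp K$ if it never does. Before the zigzag and on each crossing, the $s_j$ are monotone in time until the sequence is trapped. This gives (ii).

Let $I_0=\{1\le s_{\e m}\le2\}$. There $\dot s_{\e m}$ lies between $P^{-1/2}/T$ and $P^{1/2}/T$. So $|I_0|\le TP$, and each turn of the zigzag lasts at least $TP^{-2/3}$. On the turns with $s\geq2$ we have $Y\asymp K$, and on those with $s\leq-2$ we have $Y\asymp K^\e$. Let $J_i$ be the component of $\{|Z|\le K^{18c}\}$ that contains the $i$th turn of the second kind. On a crossing, where $Y=K^\lambda$ the speed of $Z$ is $K^{\lambda+O(\e^2)}$. This gives (iii) and (iv).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Notation}
We will fix an exponent $\alpha$, and assume for contradiction that every positive probability density in $C^\alpha$ has a classical solution on $[0,1]$. For such a solution $u\in C^{2,\alpha}$ by \cite{C}. Schauder estimates for the linearized equation then show that $\nabla u$ is $C^1$ in time.

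The constants are chosen in this order: $\e$; $q$; $a$; then $\gamma$ from Proposition~\ref{front}; an integer $N\ge\e^{-5}(\gamma^{-1}+40)$; $s_0$; $\e_0$; a small $\e_1$; a large $R$; the exponent $L$ of Lemma~\ref{lip}; $\alpha=1/(10L)$; a large $m_1$; and a small $r_1$. Constants $C$ may depend on the choices up to $R$. Constants in exponents are absolute, except for $L$.

\emph{Generation} $k$ has the parameters \eqref{param} with $m=\e^{-3(k-1)}m_1$. We omit the index $k$, and mark the objects of generation $k+1$ with a hat. Thus $\hat\Xi=K^{1/2}$. Set $S=KT$ and
\begin{gather*}
\ell_j=K^{-10j}\ell_0\quad(j=1,2,3),\\
\delta_0=K^{-22}\ell_0,\qquad\delta_1=K^{-4}\ell_0,\qquad\delta_2=T\ell_2/K,\qquad\delta_3=\hat\delta_0\ell_3/(Py_0),\\
\beta_0=T^{1/2}/S,\qquad\beta_-=P^{-3}/S,\qquad\beta_1=P^4/S,\qquad\beta_+=P^5/S.
\end{gather*}
Each generation has its own frame. That of generation $k+1$ will be $(x_1,y_0\tx_2)/\ell_3$, for a suitable tilt. So in the frame of generation $k$ the next front and its slope bound are
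\[ \tilde g(x_1)=\ell_3\,\hat g(x_1/\ell_3)/y_0,\qquad\tk(\ell)=\hat\kappa(\ell/\ell_3)/y_0. \]

We write $A\lessapprox B$ if $A\le K^{o(1)}B$, where $o(1)$ can be made as small as we like in terms of $\e$ by the choice of $q$, $a$ and $m_1$. This absorbs powers of $\log K$ and the loss $\hat K^{C/q}$ in \eqref{slab}. It also absorbs the factor $\hat K^{Ca}$ by which $y$, $\kappa$ or $\tk$ can change over $C\log\hat K$ dyadic scales. We choose $\e$ so that all the factors $P^C$ below are smaller than $T^{-1/10}$.

Estimates on the flow are proved by continuity in time: we assume them with larger constants on an initial interval, and recover them there.

\subsection{Heuristic computations}
Near the origin the flow is roughly the shear $\dot x_1=Yx_2$. Between two intervals $J_i$ it accumulates a shear of about $S$, although the time elapsed is only about $T$. The motion that the front induces on itself has unit speed in the appropriate frame, so it is negligible.

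During $J_i$ there is little shear. A perturbation of the density of size $K^{-1+3c}$ can then give the front the slope $\beta_1\gg1/S$. The following shear stretches the front, and makes it thinner, by a factor $\beta_1S\ge P$. After $N$ repetitions there is room for $\tilde g$, which is drawn during $J_{N+1}$.

Since $Y$ oscillates only boundedly many times, the flow distorts the perturbations by at most a fixed power $K^L$. Their $C^\alpha$ norm at time zero is therefore about $K^{-1+3c+2L\alpha}$, which is summable over the generations.

\subsection{The initial data}\label{sec:data}
Let $\varrho_0$ be the value of $1/\Xi$ in the first generation. Let $\bar\rho(x_2)$ be a smooth, even, positive probability density equal to $\varrho_0^2$ for $|x_2|\le1/4$. It is a steady solution of \eqref{SG}.

We follow the particle that starts at $0$, and use coordinates rotating around it at unit speed. We also divide $u$ by $\varrho_0$, divide $\rho$ by $\varrho_0^2$, and multiply time by $\varrho_0$. Then the velocity is $(u_2,-u_1)$, and $\bar\rho=1$ near the origin. The shape of the steady solution moves on a hyperbolic circle of radius $\log\Xi$, at speed comparable to $\Xi^2$. We choose the first frame so that this circle is tangent to the axis at $i$, with $s=-\e/10$ and increasing at time $0$. We then dilate the frame so that its unit of length is multiplied by $r_1$.

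In this frame let $\theta_0$ be smooth, with values in $[0,1]$, and supported in $\{|x|\le2R\}$. In $\{|x|\le R\}$ we let it equal $0$ above, and $1$ below, the set $\{|x_2-g(x_1)|\le\delta_0\}$. We call the particles that start in this part of $\{|x|\le R\}$ the \emph{layer}. The layer separates the two values of $\theta_0$, and this persists under the flow.

We add small perturbations, called \emph{packets}. A packet of generation $k$ has an index $i\le N+1$, a size $d$, and a target $f(x_1)=\mu d\,f_0(x_1/d)$. They are the following.
\begin{itemize}
\item For each $i\le N$ and each integer $0\le j\le4\log_2(K\beta_1)$, one packet with $d=2^j\ell_1$, $\mu=2^{-j/4}\beta_1$ and $f_0(x)=x\chi_0(x)$. Here $\chi_0$ is a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.
\item For $i=N+1$, one packet for each spike of $\tilde g$, with this spike as its target.
\end{itemize}
Each generation has $O(\log K)$ packets, there are finitely many profiles $f_0$ in all, and $|\mu|\le C\tk(d)$.

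Let $\cK$ be the set of all families that assign to each packet a function $\theta$ with
\begin{equation}\label{class}
|\theta|\le b:=K^{2c}\tk(d),\qquad\int|\theta|\le bd^2,\qquad\operatorname{Lip}\theta\le K^{2L},\qquad\operatorname{supp}\theta\subset\{|x|\le R\}.
\end{equation}
The integral is measured in the unit of area of generation $k$, and the last two conditions refer to the first frame. Note that $b\lessapprox K^{-1+3c}$. The set $\cK$ is convex, and compact for the product of the uniform topologies.

To an element of $\cK$ we associate the datum $\bar\rho+a\theta_0+\sum\theta$, minus the multiple of a fixed bump in $\{|x_2|>1/4\}$ that restores the total mass. By interpolation each $\theta$ has $C^\alpha$ norm at most $K^{-1/2}$ in the first frame. Hence these data are positive and bounded in $C^\alpha$. We let $\theta_0$ and every $\theta$ be transported by the flow of the solution.

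A packet is \emph{far} at a given time if $u\ge K^{15c}d^2$ on its support, in the units of its generation. A far packet can meet $E_\ell$ only if $d^2\le CK^{-15c}\ell^2/y$. So by \eqref{sparse}, in any tilt of the frame of generation $k$, and at any scale where $1/y\lessapprox1$,
\begin{equation}\label{far}
\text{far packets of generations $k$ and $k+1$ contribute }W\lessapprox K^{-3c}\,\ell\,\tk(\ell).
\end{equation}
For generation $k+1$ we used that $\hat K^{-1-2c}\le K^{-3c}/(y_0\hat K)$. Later generations satisfy the same bound by their amplitude alone.

\subsection{The inductive hypothesis}
We say that $(H_k)$ holds if there are a time interval $I$, beginning at $t_k$, and a time-independent frame with the unit of area of generation $k$, such that:
\begin{enumerate}
\item[(a)] Hypothesis (A) of Proposition~\ref{front} holds on $I$.
\item[(b)] At time $t_k$, in $\{|x|\le R\}$, the layer lies in $\{|x_2-g|\le\frac12\e_0\kappa(|x_1|)|x_1|+\delta_0\}$. Above this set $\theta_0=0$, and below it $\theta_0=1$.
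\item[(c)] At time $t_k$, the sum of the packets of earlier generations is bounded by $\kappa(|x|)/\Xi$ in $\{|x|\le R\}$, and vanishes in $\{|x|\le\ell_0\}$.
\end{enumerate}
We always obtain (A) with room to spare, so it survives a tilt at bounded speed. Note that $|I|\le C/\Xi$. We take $R$ so large that $E_{100}\subset\{|x|\le R/2\}$.

\begin{lem}\label{start}
If $r_1$ is small, then $(H_1)$ holds for every element of $\cK$.
\end{lem}

\begin{proof}
Let $I$ be the interval on which the steady shape has $|s|\le\e/10$. Only (a) needs proof. As $r_1\to0$, Lemma~\ref{stab} shows that $\nabla u$ and the flow converge uniformly to the steady ones. In particular the assumptions of Section~\ref{sec:MA} hold. In the original variables, with $U$ and $\bar U$ the two velocities,
\[ \int_{\mathbb T^2}\cof D^2u\,\nabla\p_tu\cdot\nabla\p_tu\le\int_{\mathbb T^2}\frac{\Delta u}\rho\,|\rho U-\bar\rho\bar U|^2. \]
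This is the energy estimate for the linearized equation. The right-hand side tends to $0$, because $\rho U-\bar\rho\bar U\to0$ uniformly outside a shrinking ball, on which $\int\Delta u\to0$.

Hence at a fixed small scale $z$ and $\dot z$ agree with the steady values up to a relative error $O(a)$, and $\sE\le Ca\sS$. We pass from there to scale $1$ using \eqref{mass} and Lemma~\ref{time}(a) with $\rho_*=1$. As long as the perturbation stays in $\{|x|\le3R\}$, the errors decay geometrically in $\ell$ and add up to $O(a)$. It does stay there, by \eqref{crude} and $|I|\le C/\Xi$.
\end{proof}

From now on we assume $(H_k)$. We tilt the frame by $x_2\mapsto x_2+\varphi(t)x_1$, where $\varphi(t_k)=0$ and $\dot\varphi=u_1(\ell_0,0)/\ell_0$. Then $U=(u_2,-u_1+\dot\varphi x_1)$ is horizontal at $(\ell_0,0)$. Let $\|x\|_\delta$ be the least $\ell\ge K\delta$ such that $|x_1|\le\ell$ and $|x_2|\le\ell\kappa(\ell)$.

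\begin{lem}\label{frozen}
Proposition~\ref{front} applies on $I$. With $\delta=\delta_1$, every particle in $\{|x|\le R\}$ satisfies
\begin{equation}\label{froz}
|\dot x_1|\lessapprox\|x\|_\delta,\qquad|\dot x_2|\lessapprox\|x\|_\delta\,\kappa(\|x\|_\delta).
\end{equation}
Let $\tau_i=\min J_i$. If the packets of generations $k$ and $k+1$ are far on $[t_k,\tau_1]$, then on this interval \eqref{froz} also holds with $\delta=\delta_0$.
\end{lem}

\begin{proof}
Since $|I|\le C/\Xi$, \eqref{froz} implies that particles move by at most $\Xi^{-3/4}$ times these bounds. So (B) persists, and the layer lies in $\{|x_2|\le C\kappa|x_1|+C\delta\}$. The old packets remain $\lessapprox\kappa/\Xi$, and stay outside $\{|x|\le K^{-2}\ell_0\}$.

Conversely, assume these facts. Then (i) holds, and it extends to the scales in $[\delta,\ell_0]$ up to factors $K^{o(1)}$. We check that $W\lessapprox\ell\kappa(\ell)+\delta$. For the layer use \eqref{slab}, and for the old packets \eqref{sparse}. For the other packets use \eqref{far} when $\delta=\delta_0$. When $\delta=\delta_1$, use \eqref{sparse} and the bound on their integrals, noting that $d\le K^{-5}\delta_1$.

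Thus Lemma~\ref{flat} applies with $\eta=\kappa$ and $D\lessapprox1$. Here $|\lambda'|\lessapprox1$, and \eqref{flat2} at $(\ell_0,0)$ gives $|\lambda-\dot\varphi|\lessapprox1/K$. This proves the bound for $\dot x_2$ near the origin. The remaining bounds follow from \eqref{crude}.
\end{proof}

In particular $(H_k)$ alone determines the intervals $J_i$ and the time $t_{k+1}:=\min\hat I$.

\subsection{The action of a packet}
For $h\in C_c^\infty(\mathbb R)$ let $\mathcal Ch(\omega)=c_a\int h(t)(t-\omega)^{-1}dt$. All its derivatives are bounded in the closed lower half-plane. For each profile $f_0$ we fix $h$ with $\|\re\mathcal Ch-f_0\|_{C^2(\mathbb R)}\le\e_1/4$, by truncating a multiple of the Hilbert transform of $f_0$. Fix $\chi_1\in C_c^\infty(1,2)$ with integral $1$. The \emph{model} of a packet of index $i$ is
\[ \theta^*(x)=\frac{\mu K^c}{|J_i|}\,h(x_1/d)\,\chi_1(K^cx_2/d). \]
It satisfies the first two bounds in \eqref{class}. The packet is \emph{exact} if it equals its model at the midpoint of $J_i$.

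\begin{lem}\label{action}
Assume that at time $\tau_i$ the layer satisfies $|x_2|\le K^{-1+c}|x_1|+\delta$ for $|x_1|\le\ell_0$, where $\delta_3\le\delta\le K^{-10}d$ for all packets of index $i$. Then the following holds during $J_i$.
\begin{enumerate}
\item[(a)] The layer satisfies $|x_2|\le K^{-1+4c}|x_1|+2\delta$. The particle that is at $x^*\in\operatorname{supp}\theta^*$ at the midpoint is at
\begin{equation}\label{linear}
(\lambda x_1^*+\lambda'x_2^*,\;x_2^*/\lambda)+O(K^{-9/10}d).
\end{equation}
Here $|\lambda-1|\le T^{1/2}$ and $|\lambda'|\le C|\int Ydt|$, the integral being taken from the midpoint.
\item[(b)] Suppose that the packets of index $i$ are exact. Suppose also that, after a tilt by at most $1/y_0$, the rest of the density satisfies the first hypotheses of Lemma~\ref{flat} with $\ell_+=1$, $D\lessapprox1$ and $K^{-c}\tk\lessapprox\eta$. Then, for some $\lambda_0(t)$,
\[ \Big|u_1+\sum f_t(x_1)-\lambda_0x_1\Big|\lessapprox w(|x_1|)+|x_2|\qquad\text{in }E_{2\ell_0}. \]
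The sum is over the packets of index $i$, and
\begin{equation}\label{ft}
f_t(x_1)=\frac{\mu d}{|J_i|}(f_0+e_t)(x_1/d),\qquad e_t(0)=0,\qquad\int_{J_i}\max\|e_t\|_{C^2}\,dt\le\e_1|J_i|.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(a) We bound all packets by their amplitude and use Lemma~\ref{flat} with $\eta=\kappa+K^{-1+4c}$. Since $Y\le K^{18c}$, \eqref{mass} shows that the shapes at scales in $[K\delta,\ell_0]$ are within $K^{-0.97}$ of $Z$. The bound on the layer then follows from \eqref{flat2} as in Lemma~\ref{frozen}.

By \eqref{flat1}, in the upper half-plane and for $K\delta\le|x|\le\ell_0/K$, the velocity is
\[ \big(\sigma x_1/y+|z|^2x_2/y,\;-\sigma x_2/y\big)+O(K^{-0.95}|x|),\qquad z=Z. \]
Integrating gives \eqref{linear}.

(b) Fix a scale $\ell$. Packets of index $i$ with $d\notin[K^{-5}\ell,K^5\ell]$ can be left in the proof of \eqref{flat1}, where they produce an error at most $K^{-1}y\ell\tk(\ell)$. Their functions $f_t$ are linear on $[-\ell,\ell]$ up to $K^{-1}\ell\tk(\ell)$.

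Each of the remaining packets adds $\Pi(\zeta)-\Pi(0)$ to $X$, where $\Pi=-\int\cG_p\theta\,dx$. It therefore subtracts $(\Pi(\zeta)-\Pi(0))/y$ from $u_1$. The $L^q$ bound for $X_p$ gives $|\Pi(\zeta)-\Pi(\zeta')|\lessapprox by(|\zeta-\zeta'|+\ell/K)$. So we may replace $\zeta(x)$ by $x_1/y$, at a cost of $K^{-1/2}\ell\tk(\ell)+|x_2|$ in $u_1$.

Inside the integral we replace $\zeta(x')$ by $(x_1'+Zx_2')/Y$, and drop the error in \eqref{linear}. The packet is at height at least $K^{-c}d/2$, so this has the same cost. By \eqref{green}, $\Pi/y$ becomes
\[ \frac{\mu d}{\lambda|J_i|}\int\re\mathcal Ch\Big(\frac{x_1/d-K^{-c}(\lambda'+Z/\lambda)t}\lambda\Big)\chi_1(t)\,dt. \]
We define $f_t$ as this function minus its value at $0$. Then $e_t$ is always bounded in $C^2$. Moreover $K^{-c}|\lambda'+Z/\lambda|\le CK^{-c/2}$, except on a fraction $K^{-c/4}$ of $J_i$. This gives \eqref{ft}.

We have shown that at each scale $u_1+\sum f_t$ is as close to a linear function as $u_1$ is in Lemma~\ref{flat}, up to $O(|x_2|)$. Since $|z|\lessapprox y$, the summation in that proof completes the argument.
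\end{proof}

We set $f_t=0$ outside $J_i$.

\subsection{Thinning the front}
We follow the front near the origin by a line $x_2=\beta(t)x_1$, and let $n(t)$ be the logarithm of its stretching. Set $\tx_2=x_2-\beta x_1$ and
\[ \eta(\ell)=\beta_+(\ell/\ell_2)^{1/2}+K^{-3c}\tk(\ell),\qquad\delta(t)=\max\{\delta_2e^{-n(t)},\delta_3\}. \]
Let $w$ and $\ell_*$ be as in Lemma~\ref{flat}. We define $\beta$ and $n$ by
\begin{equation}\label{line}
\dot n=U_1(x_*)/\ell_*,\qquad\dot\beta=(U_2-\beta U_1)(x_*)/\ell_*,\qquad x_*=(\ell_*,\beta\ell_*),
\end{equation}
with $\beta=n=0$ at time $\tau_1$. The choice of $\delta_2$ gives
\begin{equation}\label{init}
\eta(\ell_*)\le CT^{2/3}\beta_+\ll\beta_0\quad\text{if }\delta\le2\delta_2,\qquad P(\ell/K+\delta_0)\le2w(\ell)\quad\text{at time }\tau_1.
\end{equation}
The \emph{slope} of a particle is $\xi=x_2/x_1$.

\begin{lem}\label{thin}
Fix $i\le N+1$. Assume that every packet of generation $k$ is far from $t_k$ until its own interval begins, and that those of index less than $i$ are exact. Assume that the packets of generation $k+1$ are far on $[t_k,t_{k+1}]$. Then on $[\tau_1,\tau_i]$:
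\begin{enumerate}
\item[(a)] The shapes at scales in $[\delta,\ell_0]$ are within $o(\log K)$ of $Z$.
\item[(b)] Particles of the layer with $|x_1|\le\ell_0$ satisfy $|\tx_2|\le100w(|x_1|)$. If $|x_1|\ge\ell_*$, then $|\xi|\le\beta_+$. If also $|x_1|\le\ell_1/2$ and $t\notin\bigcup J_j$, then $\xi\ge\beta_-$. The last two bounds hold for $\beta$ too.
\item[(c)] Each packet of index less than $i$ is far after its interval.
\end{enumerate}
If $i=N+1$, then $\delta(\tau_{N+1})=\delta_3$.
\end{lem}

\begin{proof}
At time $\tau_1$ these statements follow from Lemma~\ref{frozen} and \eqref{init}. We assume them on an initial interval and improve them.

\smallskip
\emph{Step 1: The velocity.} First use the untilted frame, where $|z|\lessapprox y$. Apply Lemmas~\ref{flat} and~\ref{action}(b) with $\kappa+\beta_+$ in place of $\eta$, and evaluate at $(\ell_0,0)$ to identify the linear term. Together with \eqref{crude}, this gives for $|x|\ge\delta$
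\begin{equation}\label{motion}
\dot x_1=Ax_2+O(P|x_1|),\qquad\dot x_2=\sum f_t(x_1)+O\big(P(\beta_+|x_1|+|x_2|+\delta)\big).
\end{equation}
Here $A=A(t,x)$ satisfies $Y\lessapprox A\lessapprox Y$. So $\int A\,dt$ is at most $SP^2$ over $I_0$, at most $K^{19c}$ over each $J_j$, and at least $SP^{-2}$ between consecutive $J_j$.

Next use the tilted frame, with $\ell_+=K^{-2}\ell_1$. The shape is now $\tilde z=z/(1+\beta z)$. By (b), and since $Y\le K^{18c}$ on the $J_j$, we have $|\tilde z|\le P^9/\beta_+$ and $1/\tilde y\lessapprox1$. A point of slope $\xi$ has
\[ |x_1+\tilde z\tx_2|=|x_1|\,|1+\xi z|/|1+\beta z|. \]
Hence the particles of the layer in $E_\ell$ have $|x_1|\le\max\{P^9\ell,\ell_*\}$, and so $|\tx_2|\le P^Cw(\ell)$. Packets in their own interval do not meet $E_{\ell_+}$, and the others satisfy \eqref{far}. Lemma~\ref{flat} applies with $D=P^C$. By \eqref{line} it gives
\begin{equation}\label{normal}
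\tfrac d{dt}\tx_2=-\dot n\,\tx_2+O\big(P^C(w(|x_1|)+|\tx_2|)\big)\qquad\text{for }|x_1|\le\ell_2,\ |\tx_2|\le P\beta_+\ell_2.
\end{equation}
The same bounds give $\sm\le K^{-c}$ for $K^2\delta\le\ell\le K^{-2}\ell_2$. By \eqref{mass} the shape is nearly constant on these scales. Only an absolute constant times $\log K$ dyadic scales remain, and (a) follows.

\smallskip
\emph{Step 2: Slopes.} While $|\xi|\le\beta_+$ and $|x_1|\ge\delta/\beta_+$, \eqref{motion} gives
\begin{equation}\label{ric}
\dot\xi=-A\xi^2+\sum f_t(x_1)/x_1+O(P\beta_+),\qquad\tfrac d{dt}\log|x_1|=A\xi+O(P).
\end{equation}
The pair $(\beta,n)$ satisfies the same equations, with $f_t$ evaluated at $\ell_*$. The error in the first equation has integral $O(TP^2\beta_+)\ll\beta_0$.

On $J_j$ the terms containing $A$ are negligible. By \eqref{ft} and the geometric decay of the coefficients $\mu$, the term $\sum f_t/x_1$ has $L^1(J_j)$ norm at most $10\beta_1$. Its integral is at least $-C/K$, and it is at least $\beta_1$ if $|x_1|\le\ell_1$.

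Consider a solution of \eqref{ric} that starts, outside the interior of the $J_j$, with $-\beta_0\le\xi\le\beta_1$. Since $\beta_0SP^2\ll1$ and $\beta_0\ll\beta_-$, we obtain:
\begin{enumerate}
\item[(R)] $|\xi|\le\beta_+/2$ at all later times, and $\xi\ge-2\beta_0$ outside the $J_j$. The quantity $|x_1|$ never decreases by more than a factor $1-o(1)$. Once $\xi\ge P^{-2}/3S$ at a time outside the $J_j$, we have $\xi\ge2\beta_-$ at all later times outside them.
\end{enumerate}
This remains true if $\xi$ has jumps of total size $o(\beta_0)$.

In particular (R) holds for $\beta$, and $n$ is nondecreasing up to $o(1)$. Between consecutive $J_j$, the slope $\beta$ falls from at least $\beta_1/2$ to at most $2P^2/S$, while $\beta e^n$ is nearly constant. So $e^n$ gains a factor $P$ each time. Since $P^N\ge\hat K^{1/\gamma+40}\ge\delta_2/\delta_3$, the last assertion of the lemma follows.

\smallskip
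\emph{Step 3: The layer.} Follow a particle of the layer. If $|x_1|>\ell_*$, go back to the last time when $|x_1|=\ell_*$. At that time $\xi=\beta+o(\beta_0)$ by \eqref{init}, so we may continue its slope backward by $\beta$. If there is no such time, its slope at $\tau_1$ was $o(\beta_0)$. In both cases (R) applies, and gives the bounds on $\xi$.

It also shows that $e^nw(|x_1|)$ never decreases by more than a factor $3$ along the trajectory. Integrating \eqref{normal}, we see that $|\tx_2|/w$, which starts below $2$, stays below $20$. For $|x_1|\ge\ell_2$ this bound follows from that on the slope. This proves (b).

\smallskip
\emph{Step 4: Used packets.} By \eqref{linear}, a particle of a packet leaves $J_j$ with $x_2\asymp K^{-c}d$ and $|x_1|\le K^{19c}x_2$. By \eqref{motion}, $x_2$ is nearly constant until $\tau_{j+1}$. In this period $Yx_2^2\lessapprox u$, so $K^{16c}d^2\lessapprox u$. At time $\tau_{j+1}$ its slope lies in $[P^{-2}/3S,\,3P^2/S]$. From then on (R) gives $|x_1|\ge K^{1-2c}d$, and $x_1^2/K\lessapprox u$. This proves (c).
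\end{proof}

Step 3 applies to other particles too. Suppose that a particle satisfies one of the following conditions:
\begin{equation}\label{trap}
\begin{gathered}
|x_2|\le P(|x_1|/K+\delta_0)\text{ at time }\tau_1;\qquad |x_1|\le\ell_*\text{ and }|\tx_2|\le2\delta\text{ at some time};\\
\text{its distance to the layer is at most }\hat K^{-3}|x|\text{ at some time}.
\end{gathered}
\end{equation}
Then it is \emph{trapped}: afterwards $|\tx_2|\le Cw(|x_1|)$, and (R) holds when $|x_1|\ge\ell_*$. In the third case we continue its slope backward by that of the nearby particle of the layer. In the same way, a particle with $|x|\le\varrho\le\delta_2$ at time $t'$ is trapped with $\delta$ replaced by
\begin{equation}\label{bigdelta}
\delta^\varrho(t)=\max\{\delta(t),\varrho e^{n(t')-n(t)}\}.
\end{equation}

\subsection{Copying the front}

\begin{lem}\label{copy}
Assume the hypotheses of Lemma~\ref{thin}, and that all packets of generation $k$ are exact. Then $(H_{k+1})$ holds on $\hat I$.
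\end{lem}

\begin{proof}
On $[\tau_{N+1},t_{k+1}]$ we take $\eta=\tk$ and $\delta=\delta_3$, and continue $\beta$ by \eqref{line}. We claim that $|\beta|\le1/y_0$, and that for $|x_1|\le\ell_0$ the layer satisfies
\begin{equation}\label{two}
|\tx_2|\le C(\tk(|x_1|)|x_1|+\delta_3),\qquad|x_2|\le(|x_1|/P+C\ell_3)/y_0,
\end{equation}
with $C$ independent of $s_0$. This holds at time $\tau_{N+1}$ by Lemma~\ref{thin}.

Assume \eqref{two}. Up to the negligible contribution of the packets, $\sm\le C(y/y_0)(1/P+\ell_3/\ell)$ for $\ell_3\le\ell\le\ell_0$. For smaller $\ell$ we have $\sm\le Cy(\tk+\delta_3/\ell)$ in the tilted frame. Now $Y\le e^{-s_0}y_0$. So for $s_0$ large, \eqref{mass} shows that all shapes at scales in $[K\delta_3,\ell_0]$ are within distance $1$ of $Z$.

Packets of index $N+1$ are far after their interval, by the first part of Step 4 above. Lemmas~\ref{flat} and~\ref{action}(b) therefore give
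\begin{equation}\label{write}
\begin{aligned}
\tfrac d{dt}\tx_2&=\sum\Big(f_t(x_1)-\frac{x_1}{\ell_*}f_t(\ell_*)\Big)+O\big(P(\tk(|x_1|)|x_1|+|\tx_2|+\delta_3)\big),\\
|\dot x_1|&\le P(|x_1|+y_0|\tx_2|+K\delta_3).
\end{aligned}
\end{equation}
The errors are negligible over a time $TP$. The targets vanish near $0$ and add up to $\tilde g$. By \eqref{ft}, the terms $e_t$ contribute at most
\[ C\e_1\sum\tk(d)\min\{(|x_1|+\ell_*)/d,\,1\}\,|x_1|\le C\e_1\tk(|x_1|)|x_1|. \]
Evaluating \eqref{write} at $(\ell_0,0)$, where $U$ is horizontal, we get $|\beta|\le C\e_1/y_0$. The untilted version of \eqref{write} is $\dot x_2=\sum f_t+O(P(|x_1|+\ell_3)/y_0)$ on the layer. Together these estimates recover \eqref{two}.

At time $\tau_{N+1}$ the layer had $|\tx_2|\le K^{-c}\tk|x_1|+C\delta_3$ for $|x_1|\le2R\ell_3$. So at time $t_{k+1}$ it satisfies
\[ |\tx_2-\tilde g(x_1)|\le C\e_1\tk(|x_1|)|x_1|+C\delta_3\qquad\text{for }|x_1|\le R\ell_3. \]
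We take as the new frame $(x_1,y_0\tx_2)/\ell_3$, frozen at time $t_{k+1}$. For small $\e_1$, the last inequality is (b).

In the new frame a packet of index $N+1$ and size $d=\ell_3\hat d$ lies at height comparable to $K^{1-2c}\hat d\gg\hat d$, and has amplitude at most $K^{-1+3c}\hat\kappa(\hat d)$. The other packets of generation $k$ are far, so they lie outside the new ball of radius $R$, as do the older ones. This gives (c).

On $\hat I$ we have $Y\asymp y_0$. By \eqref{crude}, the second bound in \eqref{two} persists on this interval. Now apply \eqref{mass} and Lemma~\ref{time}(a) between the scales $\ell_0$ and $\ell_3$. The spikes of $\tilde g$ have size at most $\varpi\ell_3$, and $|\beta|\le C\e_1/y_0$. So the values of $\sm$ on these dyadic scales add up to $O(a)$. Hence $z(\ell_3)$ and its derivative agree with $Z$ and $\dot Z$ up to a relative error $O(a)$, and $\sE\le Ca\sS$. The new frame moves at bounded normalized speed relative to the old one. So (a) follows from Proposition~\ref{front}(iv).
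\end{proof}

\subsection{The past of a packet}
It remains to show that exact packets come from data in $\cK$. Put $\delta(t)=\delta_0$ on $[t_k,\tau_1)$. We call a particle \emph{clear} at a time in $[t_k,t_{k+1}]$ if
\[ \delta(t)\le|x|\le\tfrac12K^{-2}\ell_0 \]
and its distance to the layer is at least $\hat K^{-3}|x|$. We call it \emph{incoming} for generation $k$ if at time $t_k$
\[ \Xi^{1/2}(|x_1|/K+\delta_0)\le|x_2|\le\delta_1. \]

\begin{lem}\label{past}
\textup{(a)} Assume the hypotheses of Lemma~\ref{thin}. Consider a particle that lies, at the midpoint of $J_i$, in the support of a model of index $i$ and size $d$. Then it is clear from $t_k$ until that time, and $u\ge2K^{15c}d^2$ along it on $[t_k,\tau_i]$. It is incoming, and at time $t_k$ it has $|x_1|\ge|x_2|$ and $|x_1x_2|\ge K^{1/2}d^2$.

\textup{(b)} Assume the hypotheses of Lemma~\ref{copy}. A particle that is incoming for generation $k+1$ is clear on $[t_k,t_{k+1}]$ and incoming for generation $k$. If its position $\hat x$ in the new frame at time $t_{k+1}$ has $|\hat x_1|\ge|\hat x_2|$, then in the new units $u\ge K^{-5}|\hat x_1\hat x_2|$ along it on $[t_k,t_{k+1}]$.
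\end{lem}

\begin{proof}
In both parts, the upper bounds on $|x|$ and $|x_2|$ follow from \eqref{froz} with $\delta=\delta_1$. Suppose that a particle fails one of the lower bounds required for being clear or incoming. By \eqref{froz} with $\delta=\delta_0$ and \eqref{trap}, it is then trapped.

(a) Trapped particles satisfy $|x_2|\le2\beta_+|x_1|+C\delta$, which contradicts \eqref{linear} at time $\tau_i$. So the particle is incoming and is clear until $\tau_i$. During $J_i$ it is clear by Lemma~\ref{action}(a).

Next we repeat Step 4 of Lemma~\ref{thin} backward in time. This is possible because our estimates for \eqref{motion} are invariant under $(t,x_1)\mapsto(-t,-x_1)$. The condition $|x_1|\ge\delta/\beta_+$ in \eqref{ric} holds, since otherwise the particle would be trapped. We obtain the bound for $u$ on $I_0$. At the beginning of $I_0$ we also have $x_1\le-K^{1-2c}d$ and $\beta_-|x_1|\le x_2\le\beta_+|x_1|$.

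Further back, \eqref{froz} shows that $x_2$ is nearly constant, and \eqref{crude} shows that $|x_1|$ is at least half its later value. The remaining claims follow.

(b) Consider a particle that is trapped at time $\tau_{N+1}$, or is not clear at some later time. By \eqref{write} it has $|\tx_2|\le C(\tk|x_1|+\delta_3)$ at time $t_{k+1}$, so it is not incoming. This proves the first statement.

For the second, let $\mathsf a=|x_1\tx_2|$ at time $t_{k+1}$. By \eqref{write}, both factors change by at most a factor $2$ on $[\tau_{N+1},t_{k+1}]$. Let $\varrho=|x(t')|\ge\delta(t')$, where $t'\in[\tau_1,\tau_{N+1}]$. We claim that $\mathsf a\lessapprox K\varrho^2$. This is trivial if $\varrho\ge\delta_2$, because $\mathsf a\le\ell_3^2$.

Otherwise the particle is trapped with the function \eqref{bigdelta}. Let $\Lambda=e^{n(\tau_{N+1})-n(t')}$. Since the particle ends far outside the region $|\tx_2|\le Cw$, its final height is at most $C\varrho/\Lambda$. After the last time when $|x_1|\le K\delta^\varrho$, its slope is $\beta+o(\beta_-)$. By \eqref{ric}, $\xi x_1$ and $\beta e^n$ are nearly constant between the $J_j$, while $x_1$ and $n$ are nearly constant on them. Hence its final abscissa satisfies $|x_1|\lessapprox K\varrho\Lambda$. This proves the claim.

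For $t'<\tau_1$ we have $|x(\tau_1)|\le K|x(t')|$ by \eqref{froz}. In all cases $\mathsf a\lessapprox K^3|x|^2\lessapprox K^4u$. Finally, $u$ and area scale by the same factor under a change of frame.
\end{proof}

\begin{lem}\label{lip}
There is $L$, independent of $\alpha$ and $m_1$, with the following property. Assume the hypotheses of Lemma~\ref{copy} for the generations before $k$, and those of Lemma~\ref{thin} for generation $k$. Then the pull-back to time $0$ of each model of index $i$ has Lipschitz constant at most $K^{2L}/2$ in the first frame.
\end{lem}

\begin{proof}
Let $x(t)$ be a particle in the support of the model. By Lemma~\ref{past} it is clear at all earlier times. We claim that at such a time, in any generation, all sections centered at $x$ and contained in the ball of radius $\hat K^{-3}|x|$ have shape within $o(\log K)$ of $Z$. Here and below the parameters are those of the current generation.

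Assume the claim up to some time, and let $x'$ be a particle in one of these sections. By Lemma~\ref{rough},
\[ |U(x')-U(x)|_Y\lessapprox|x'-x|_Y,\qquad\text{where }|v|_Y^2=v_1^2/Y+Yv_2^2. \]
A generation lasts at most $C/\Xi$, so this rate is negligible. By Proposition~\ref{front}(ii), $Y$ is comparable to a step function with at most $CN\log K$ jumps, each by a factor $2$. Hence distances from $x$ are distorted by at most a fixed power of $K$ in each generation. The same is true of the changes of frame.

Since $\log K$ grows geometrically, the total distortion since time $0$ is at most $K^L$. We take $L$ so large that these sections contain the ball of radius $K^{-L}$, and that the models have Lipschitz constant at most $K^L/2$, both in the first frame.

We now recover the claim. The largest of these sections is $O(\log\hat K)$ dyadic scales below the section centered at $0$ that passes through $x$. So its shape is within $o(\log K)$ of $Z$. Inside it $\theta_0$ is constant and there are no old packets. We apply \eqref{mass} with $\rho_*=\rho(x)$.

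Down to the distance $K^{-4L}$ there are $O(L\log K)$ dyadic scales, and on each $\sm\le K^{-1/2}$. If $|x'-x|\le K^{-4L}$, the two particles were within $|x'-x|^{3/4}$ of each other at time $0$. Hence $|\rho(x')-\rho(x)|\le|x'-x|^{3\alpha/4}$, and the sum over these scales is small too. This proves the claim, and the lemma.
\end{proof}

\subsection{Conclusion of the proof}
Let $\cK_1=\cK$. Let $\cK_{k+1}$ be the set of elements of $\cK_k$ that satisfy the hypotheses of Lemma~\ref{copy} in generation $k$. By Lemmas~\ref{start} and~\ref{copy}, $(H_k)$ holds on $\cK_k$, with the interval and the frame constructed above.

The endpoints of the $J_i$, the time $t_{k+1}$, and the frames at the midpoints of the $J_i$ are uniformly continuous functions on $\cK_k$. Indeed, by Lemma~\ref{stab}, the flow, $\nabla u$ and hence the shapes depend continuously on the point of the compact set $\cK$. Each time we use is one at which a coordinate of a shape crosses a fixed level with speed at least $1$, inside an interval located earlier in the same way. Each tilt solves an ordinary differential equation that depends continuously on the datum and is locally Lipschitz for every datum in $\cK$, and these solutions are uniformly bounded.

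By the Tietze theorem we extend these functions continuously to $\cK$. We keep the times in the interval of existence, the tilts within their original bounds, and $|J_i|\ge T/P$. Set $t_0=t_1=0$.

We define a continuous map $\cK\to\cK$. Given an element of $\cK$, solve \eqref{SG}. For each packet, of generation $k$, index $i$ and size $d$, do the following.
\begin{enumerate}
\item Pull back its model from the midpoint of $J_i$ to time $0$.
\item Multiply by a fixed cutoff that equals $1$ on $\{|x|\le1\}$ and is supported in $\{|x|\le R\}$.
\item Let $u_{\min}$ be the minimum of $u$ along the trajectory of a point, between the times $t_{k-1}$ and $\max\{t_k,\tau_i\}$. Multiply by a continuous function of $u_{\min}$ with values in $[0,1]$, which is $0$ below $K^{15c}d^2$ and $1$ above $2K^{15c}d^2$.
\item Replace the positive and negative parts by their largest minorants with Lipschitz constant $K^{2L}/2$.
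\end{enumerate}
The last three operations do not increase the absolute value, so the result satisfies \eqref{class}. By the Schauder-Tychonoff theorem the map has a fixed point.

We claim that the fixed point belongs to every $\cK_k$. Suppose that it belongs to $\cK_k$. By (3), the packets of generations $k$ and $k+1$ are far at the times required in Lemma~\ref{thin}. Suppose that the packets of generation $k$ and index less than $i$ are exact, and consider one of index $i$.

By Lemma~\ref{past}, the particles of its model are incoming for the first generation, so (2) has no effect. By the same lemma they satisfy $u\ge2K^{15c}d^2$ on $[t_k,\tau_i]$. They also satisfy $u\ge\Xi^{-10}K^{1/2}d^2\ge2K^{15c}d^2$ on $[t_{k-1},t_k]$. So (3) has no effect. By Lemma~\ref{lip}, neither has (4). Hence the packet is exact. By induction on $i$, the fixed point belongs to $\cK_{k+1}$.

Thus a single classical solution satisfies $(H_k)$ for every $k$, on nested time intervals. By \eqref{crude}, $\sup u_{22}\ge1/C$ at time $t_k$ in the frame of generation $k$. Tilts do not change $u_{22}$, and each passage to the next frame divides it by $y_0$. Hence $D^2u$ is unbounded in the first frame, which is a contradiction.

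So some positive datum in $C^\alpha$ has a maximal time of existence $t_*\le1$. If $\int_0^{t_*}\|D^2u\|_{L^\infty}dt$ were finite, the flow would be bi-Lipschitz up to $t_*$. Then $\|\rho\|_{C^\alpha}$ would stay bounded, and the solution would continue past $t_*$ by \cite{L}. Finally, a bound for any H\"older norm of $\rho$ would bound $D^2u$ by \cite{C}. \qed

\section{Appendix}

We prove the continuity with respect to the data that was used above. The main inequality in the proof is a periodic version of a stability bound of Manole, Balakrishnan, Niles-Weed and Wasserman \cite{MBNW}.

\begin{lem}\label{stab}
Let $(\rho,u)$ and $(\rho^j,u^j)$ be classical solutions of \eqref{SG} on $[0,1]$. Assume that $\rho^j_0\to\rho_0$ in $L^1$, and that the $\rho^j_0$ have a common positive lower bound. Then $\nabla u^j$ and the flows converge uniformly on $[0,1]\times\mathbb T^2$.
\end{lem}

\begin{proof}
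Let $x$ and $x'$ be random points with laws $\rho_0$ and $\rho_0^j$ modulo $\mathbb Z^2$, such that $\mathbb E|x-x'|^2\to0$. Move them by the respective flows. Since $D^2u$ is bounded above and below,
\[ B(x',\xi):=u(x')+u^*(\xi)-x'\cdot\xi\asymp|\nabla u(x')-\xi|^2, \]
with constants depending only on $u$.

The function $B$ is $|x'-\xi|^2/2$ plus a periodic function of $x'$ and a periodic function of $\xi$. Both $\nabla u^j(x')$ and $\nabla u(x)$ are uniformly distributed on the torus, and $\nabla u^j$ is the optimal transport map. Therefore $\mathbb EB(x',\nabla u^j(x'))\le\mathbb EB(x',\nabla u(x))$, that is,
\[ \mathbb E|\nabla u^j(x')-\nabla u(x')|^2\le C\,\mathbb E|x-x'|^2. \]
It follows that $\frac d{dt}\mathbb E|x-x'|^2\le C\,\mathbb E|x-x'|^2$. So $\nabla u^j\to\nabla u$ in $L^2$, uniformly in time. By convexity the convergence is uniform. The flows converge because the limit velocity is Lipschitz.
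\end{proof}

\end{document}
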